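# On elliptic curves over the fields $\mathbb Q(\mu_q)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ be an elliptic curve with $L(E,1)\neq0$. We give a condition on a prime $q$, involving only the factorisation of $q-1$ and the order of $E(\mathbb F_q)$, under which $E$ has finitely many points over the real cyclotomic field $\mathbb Q(\mu_q)^+$. We deduce that, in every family of quadratic twists, all the curves with nonzero central value, except at most two, have rank zero over infinitely many of these fields. We also prove that there is an elliptic curve without complex multiplication such that, for infinitely many primes $q$, no twist of its $L$-function by a character modulo $q$ vanishes at $1$.

## INTRODUCTION

Let $E$ be an elliptic curve over $\mathbb Q$ and $q$ a prime number. Write $K_q=\mathbb Q(\mu_q)$ for the field of $q$-th roots of unity and $K_q^+$ for its maximal real subfield. The rank of $E(K_q)$ is controlled by the values $L(E,\chi,1)$, where $\chi$ runs through the Dirichlet characters modulo $q$. Indeed, K. Kato proved that the $\chi$-part of $E(K_q)$ is finite if $L(E,\chi,1)\neq0$ ([9], cor. 14.3). The heuristics of B. Mazur and K. Rubin predict that these values vanish only for characters of bounded order ([12]).

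The known bounds are far from this prediction. In 2002, G. Chinta showed that the rank of $E(K_q)$ is $O(q^{7/8+\varepsilon})$ ([3]). A. Dasgupta and R. Khan lowered the exponent to $45/52$ ([5]), and a recent preprint reaches $7/10$ ([18]). One may ask for less: does the rank remain bounded along some infinite sequence of primes $q$? We know of no curve without complex multiplication for which this has been proved, even for the fields $K_q^+$.

We prove here that such curves exist, and that the rank can be zero. For the fields $K_q^+$, every rational $j$-invariant occurs. The results are unconditional, but they fall short of treating every curve. We obtain nothing when $L(E,1)=0$, and in each family of twists there remain two possible exceptions, which the proof does not identify.

## 1. Statement of the results

If $E$ has good reduction at $q$, put $a_q(E)=q+1-\#E(\mathbb F_q)$. For the trivial character $\chi$, the notation $L(E,\chi,s)$ means $L(E,s)$.

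**Theorem.** *Let $E/\mathbb Q$ be an elliptic curve with $L(E,1)\neq0$. There is a constant $c(E)$ with the following property. Let $q=2n+1$ be a prime such that:*

*1) $n$ is a prime or a product of two distinct primes, and its prime divisors exceed $c(E)$;*

*2) $n$ is prime to $\#E(\mathbb F_q)$.*

*Then $L(E,\chi,1)\ne0$ for every even character $\chi$ modulo $q$, and $E(K_q^+)$ is equal to the finite group $E(\mathbb Q)$.*

A sieve provides infinitely many primes satisfying condition 1. The difficulty is condition 2. It concerns $a_q(E)$ modulo a prime which, for the primes the sieve provides, exceeds $q^{1/4}$. This is outside the range of the effective forms of Chebotarev's theorem.

For a squarefree integer $D$, let $E_D$ be the quadratic twist of $E$ by $D$.

**Corollary 1.** *Let $E/\mathbb Q$ be any elliptic curve. With at most two exceptions, every squarefree $D$ such that $L(E_D,1)\neq0$ has the following property. There are infinitely many primes $q$ for which $L(E_D,\chi,1)\ne0$ for all even $\chi$ modulo $q$, and $E_D(K_q^+)=E_D(\mathbb Q)$ is finite.*

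There are infinitely many $D$ with $L(E_D,1)\neq0$ ([13]), so this statement is never empty.

To pass to the whole field $K_q$, consider the curves
$$E^+:\ y^2=(x+1)(x^2+4),\qquad E^-:\ y^2=(x-1)(x^2+4).$$
Their $j$-invariant $2^4\cdot 11^3/5^2$ is not an integer, so they have no complex multiplication.

**Corollary 2.** *For at least one curve $E\in\{E^+,E^-\}$, there are infinitely many primes $q$ such that $L(E,\chi,1)\neq0$ for every character $\chi$ modulo $q$, and $E(K_q)=E(\mathbb Q)$ is finite.*

In both corollaries, the proof shows that the number of suitable primes $q\le x$ is not $o(x/\log^2x)$.

## 2. Principle of the proof

Let $q=2\ell\ell'+1$, where $\ell<\ell'$ are odd primes. The even characters modulo $q$ have order $1$, $\ell$, $\ell'$ or $\ell\ell'$. Chinta's theorem deals with the order $\ell\ell'$. For a character of prime order, a classical congruence shows that $L(E,\chi,1)$ can vanish only if this order divides $a_q(E)-2$.

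We choose $q$ so that $\ell'$ is much larger than $\sqrt q$. By Hasse's bound, the congruence modulo $\ell'$ is then an equality. Thus there is a single obstruction, namely
$$a_q(E)\equiv2 \pmod \ell .$$
Two curves with opposite traces at $q$ cannot both satisfy it. This gives Corollary 1.

The odd characters of order $2\ell$ and $2\ell'$ are compared in the same way with the quadratic character modulo $q$. For $E^\pm$, the algebraic part of the corresponding $L$-value is odd, hence nonzero. By Waldspurger's formula it is a square, up to a fixed factor. For most $q$ it is too small to be divisible by $\ell^2$ or $\ell'^2$. This gives Corollary 2.

## 3. Modular symbols

Let $N$ be the conductor of $E$, and $f$ the newform of weight $2$ and level $N$ attached to $E$ ([1]). For $r\in\mathbb Q$, put
$$\lambda(r)=2\pi\int_0^\infty f(r+iy)\,dy .$$
Then $\lambda(0)=L(E,1)$, $\lambda(r+1)=\lambda(r)$ and $\lambda(-r)=\overline{\lambda(r)}$.

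Let $\Lambda$ be the lattice of periods of $2\pi i f(z)\,dz$ on $X_0(N)$. It is stable under complex conjugation. Define $\Omega,\Omega'>0$ by
$$\Lambda\cap\mathbb R=\mathbb Z\Omega,\qquad \Lambda\cap i\mathbb R=\mathbb Z\,i\Omega'.$$
Every element of $\Lambda$ has the form $(s\Omega+it\Omega')/2$ with $s,t\in\mathbb Z$. If $s$ is even, then $it\Omega'/2$ lies in $\Lambda$, so $t$ is even. The converse holds in the same way, so $s\equiv t\pmod 2$.

Let $q=2n+1$ be an odd prime not dividing $N$. We use the following standard facts ([11], and [4], chap. II). For $1\le a\le q-1$, the difference $\lambda(a/q)-\lambda(0)$ lies in $\Lambda$. The Hecke operator at $q$ gives
$$\sum_{a=1}^{q-1}\lambda(a/q)=\bigl(a_q(E)-2\bigr)L(E,1).\tag{1}$$
For every nontrivial character $\chi$ modulo $q$, one has
$$\sum_{a=1}^{q-1}\bar\chi(a)\lambda(a/q)=\tau(\bar\chi)\,L(E,\chi,1),\tag{2}$$
where the Gauss sum $\tau(\bar\chi)$ has absolute value $\sqrt q$.

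Write
$$\lambda(a/q)-\lambda(0)=\frac{s_a\Omega+it_a\Omega'}2,\qquad s_a\equiv t_a \pmod 2.\tag{3}$$
Put $\rho=L(E,1)/\Omega$. For nontrivial $\chi$, put
$$S(\chi)=\sum_{a=1}^{n}\bar\chi(a)s_a\quad\text{if $\chi$ is even},\qquad S(\chi)=\sum_{a=1}^{n}\bar\chi(a)t_a\quad\text{if $\chi$ is odd}.$$

**Lemma 1.** *We have*
$$\sum_{a=1}^n s_a=-\rho\cdot\#E(\mathbb F_q).\tag{4}$$
*In particular, $\rho$ is rational. For nontrivial $\chi$, the number $\tau(\bar\chi)L(E,\chi,1)$ equals $\Omega S(\chi)$ if $\chi$ is even, and $i\Omega'S(\chi)$ if $\chi$ is odd.*

Proof: Subtract $\lambda(0)$ from each $\lambda(a/q)$ in (1) and (2). The right side of (1) becomes $(a_q(E)-q-1)L(E,1)$. The right side of (2) is unchanged, since $\chi$ is nontrivial. Now group the terms $a$ and $q-a$, using $s_{q-a}=s_a$ and $t_{q-a}=-t_a$. ∎

Let $\epsilon_q$ be the quadratic character modulo $q$. Congruences of the following kind are classical; see for instance [6].

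**Lemma 2.** *Let $\psi$ be a character modulo $q$ whose order is an odd prime $\ell$.*

*1) If $L(E,\psi,1)=0$, then $\ell$ divides the integer $\rho\cdot\#E(\mathbb F_q)$.*

*2) If $q\equiv3\pmod 4$ and $L(E,\epsilon_q\psi,1)=0$, then $\ell$ divides the integer $S(\epsilon_q)$.*

Proof: The character $\psi$ is even, because its order is odd. Its nonzero values are congruent to $1$ modulo the prime ideal $\mathfrak l$ of $\mathbb Z[\mu_\ell]$ above $\ell$. By (4),
$$S(\psi)\equiv-\rho\cdot\#E(\mathbb F_q)\pmod{\mathfrak l}.$$
If $q\equiv3\pmod4$, the characters $\epsilon_q$ and $\epsilon_q\psi$ are odd, and
$$S(\epsilon_q\psi)\equiv S(\epsilon_q)\pmod{\mathfrak l}.$$
Both assertions follow from Lemma 1 and the equality $\mathfrak l\cap\mathbb Z=\ell\mathbb Z$. ∎

## 4. The primes $q$

Call a pair $(u,v)$ of positive integers *admissible* if
$$16\mid v,\qquad \gcd(u,v)=1,\qquad \gcd\Bigl(\frac{u-1}2,v\Bigr)=1 .$$
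The last condition says that $u\equiv3\pmod 4$ and that $u\not\equiv1$ modulo each odd prime divisor of $v$. We use the following theorem of D. R. Heath-Brown ([7], lemma 1, with $K=2$).

**Proposition.** *Let $(u,v)$ be admissible. There are constants $\alpha\in(1/4,1/2)$ and $\delta>0$ with the following property. Let $\mathcal Q(u,v)$ be the set of primes $q=2n+1\equiv u\pmod v$ such that $n$ is prime, or $n=\ell\ell'$ with $\ell,\ell'$ prime and*
$$n^{\alpha}\le\ell\le n^{1/2-\delta}.$$
*Then, for large $x$, the number of $q\le x$ in $\mathcal Q(u,v)$ is $\gg x/\log^2x$.*

For a given curve $E$, every large enough $q\in\mathcal Q(u,v)$ satisfies condition 1 of the theorem.

**Lemma 3.** *Let $d$ be a squarefree integer other than $1$ and $3$. There is an admissible pair $(u,v)$ such that $\left(\frac dq\right)=-1$ for every prime $q\equiv u\pmod v$.*

Proof: Take $v=48|d|$. If $q\equiv-1\pmod v$, quadratic reciprocity shows that $\left(\frac dq\right)$ is the sign of $d$.

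1) If $d<0$, take $u=v-1$.

2) Suppose $d>0$ is even. Take $u\equiv3\pmod{32}$ and $u\equiv-1$ modulo the odd part of $v$. Compared with the class $-1$, this changes $\left(\frac2q\right)$ and none of the symbols $\left(\frac sq\right)$ for odd primes $s\mid d$.

3) Suppose $d>0$ is odd. Then $d$ has a prime divisor $s\ge5$. There are at least two nonresidues modulo $s$, so we can choose a nonresidue $g\not\equiv-1$. Take $u\equiv-g\pmod s$ and $u\equiv-1\pmod{v/s}$. Compared with the class $-1$, only the factor $\left(\frac sq\right)$ changes.

In each case the pair is admissible. ∎

In the next lemma, Hasse's bound turns a congruence modulo a large prime divisor of $q-1$ into an equality, as in A. Kraus's argument in [10], §7.1.

**Lemma 4.** *Let $q=2n+1$ be a large enough element of $\mathcal Q(u,v)$. Let $E$ and $E'$ be elliptic curves over $\mathbb Q$ with good reduction at $q$, such that $a_q(E')=-a_q(E)$. Then $n$ is prime to at least one of $\#E(\mathbb F_q)$ and $\#E'(\mathbb F_q)$.*

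Proof: Let $\ell$ be the least prime divisor of $n$. Suppose that $n$ is not prime to $\#E(\mathbb F_q)$. We claim that
$$a_q(E)\equiv2\pmod\ell.\tag{5}$$
We have $\#E(\mathbb F_q)\equiv2-a_q(E)\pmod n$. So either (5) holds, or $n=\ell\ell'$ and $\ell'$ divides $a_q(E)-2$. In the second case, for large $q$,
$$\ell'\ge n^{1/2+\delta}>2\sqrt q+2\ge|a_q(E)-2| .$$
Hence $a_q(E)=2$, and (5) holds again.

If $n$ were not prime to $\#E'(\mathbb F_q)$ either, the same argument would give $-a_q(E)\equiv2\pmod\ell$. Then $\ell$ would divide $4$, which is impossible because $n$ is odd. ∎

## 5. The curves $E^+$ and $E^-$

In this section $E$ is one of $E^+$ and $E^-$. Each is the twist of the other by $-1$. They are the strong Weil curves 20A1 and 80B1 of J. Cremona's tables ([4]), and their period lattices are the lattices $\Lambda$ of the corresponding newforms. Their discriminant $-6400$ is negative, and the tables give
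$$\rho=\frac16\ \text{ for }E^+,\qquad \rho=\frac12\ \text{ for }E^- .\tag{6}$$

The pair $(3,80)$ is admissible. If $q\equiv3\pmod{80}$, then $-1$ and $5$ are nonresidues modulo $q$, and $\epsilon_q$ is odd. The parity argument below is of the kind used by S. Zhai in [17].

**Lemma 5.** *For every prime $q\equiv3\pmod{80}$, the integer $S(\epsilon_q)$ is odd.*

Proof: After a translation, $E^\pm$ has the equation
$$y^2=X(X^2\mp2X+5).$$
The quadratic factor has discriminant $-16$, which is not a square modulo $q$. So $(0,0)$ is the only point of order $2$ in $E(\mathbb F_q)$.

If $y\neq0$, the double of $(X,y)$ has abscissa $(X^2-5)^2/4y^2$. This is nonzero, since $5$ is not a square modulo $q$. Hence $E(\mathbb F_q)$ has no point of order $4$, and
$$\#E(\mathbb F_q)\equiv2\pmod4 .$$
By (4) and (6), the sum $s_1+\dots+s_n$ is odd. By (3), it is congruent to $S(\epsilon_q)$ modulo $2$. ∎

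**Lemma 6.** *There is a rational number $\kappa>0$, depending only on $E$, such that for every prime $q\equiv3\pmod{80}$ with $q>3$,*
$$|S(\epsilon_q)|=\kappa\,b_q^2\quad\text{for some nonzero integer } b_q .$$

Proof: Put $k=\mathbb Q(\sqrt{-q})$. The primes $2$ and $5$ are inert in $k$. Since $N$ is $20$ or $80$, the exponent of $2$ in $N$ is even and that of $5$ is odd. Let $B$ be the quaternion algebra over $\mathbb Q$ ramified at $5$ and $\infty$.

We apply Waldspurger's formula [16], in the explicit form of [2], th. 1.2, to the trivial character of the class group of $k$. Choose an embedding $k\subset B$ and an order $R\subset B$ of reduced discriminant $N$ containing $O_k$. The functions on the finite set
$$X_R=B^*\backslash\widehat B^*/\widehat R^*$$
with the same Hecke eigenvalues as $f$ away from $N$ form a line. For a generator $\phi$ of this line, the formula reads
$$L(E,1)\,L(E,\epsilon_q,1)=\frac{8\pi^2(f,f)}{\sqrt q\ \langle\phi,\phi\rangle}\ \Bigl|\sum_{t\in\operatorname{Pic}(O_k)}\phi(t)\Bigr|^2.\tag{7}$$
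Here $(f,f)$ is the Petersson norm on $\Gamma_0(N)$. The pairing $\langle\ ,\ \rangle$ is the usual one on $X_R$, weighted by the unit groups, and $\operatorname{Pic}(O_k)$ maps to $X_R$ through $\widehat k^*\subset\widehat B^*$.

The order $R$ is maximal at every odd prime. At $2$, it is conjugate to $O+2^eM_2(\mathbb Z_2)$, where $4^e=N/5$ and $O\subset M_2(\mathbb Z_2)$ is the ring of integers of the unramified quadratic extension of $\mathbb Q_2$. So the conjugacy class of $\widehat R$ under $\widehat B^*$ does not depend on $q$. By right translation, the sets $X_R$ are identified with a single set, compatibly with the Hecke operators and the pairings.

The eigenvalues of $f$ are rational. We may therefore fix, independently of $q$, a generator $\phi$ with integer values. Let $b_q\in\mathbb Z$ be the sum in (7). By Lemma 1,
$$|S(\epsilon_q)|=\frac{\sqrt q\,|L(E,\epsilon_q,1)|}{\Omega'}.\tag{8}$$
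Since $L(E,1)\ne0$, formulas (7) and (8) give $|S(\epsilon_q)|=\kappa b_q^2$ with $\kappa>0$ independent of $q$. By Lemma 5, the left side is a nonzero integer. Hence $b_q\neq0$ and $\kappa$ is rational. ∎

**Lemma 7.** *The number of primes $q=2n+1\le x$ in $\mathcal Q(3,80)$ such that $n$ is not prime to $S(\epsilon_q)$ is $o(x/\log^2x)$.*

Proof: Put $\eta=2\alpha-1/2$, so that $0<\eta<1/2$. Let $\ell$ be a prime dividing both $n$ and $S(\epsilon_q)$. We have $\ell\ge n^\alpha$. For large $q$, the prime $\ell$ therefore divides neither the numerator nor the denominator of $\kappa$. By Lemma 6 it divides $b_q$, so $|b_q|\ge n^\alpha$. It follows from (8) that
$$|L(E,\epsilon_q,1)|\gg q^{\eta}.\tag{9}$$

On the other hand, Heath-Brown's large sieve for real characters ([8]; see [14] for this consequence) gives, for every $\varepsilon>0$,
$$\sum_{q\le x}|L(E,\epsilon_q,1)|^2\ll x^{1+\varepsilon},$$
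where $q$ runs through the primes not dividing $N$. Take $\varepsilon=\eta$. Then (9) holds for $O(x^{1-\eta})$ primes $q$ between $x/2$ and $x$. Summing over dyadic intervals gives the lemma. ∎

## 6. Proofs of the stated results

Let $E/\mathbb Q$ be an elliptic curve. We use the following three known results.

(A) (Chinta [3].) For every $\gamma>7/8$ and every prime $q$ large enough in terms of $E$ and $\gamma$, one has $L(E,\chi,1)\neq0$ for all characters $\chi$ modulo $q$ of order greater than $q^\gamma$. In particular, for large $q$, this holds for the characters of order $(q-1)/2$ and $q-1$.

(B) (Kato [9], cor. 14.3.) Let $F/\mathbb Q$ be a finite abelian extension. If $L(E,\chi,1)\neq0$ for every character $\chi$ of $\operatorname{Gal}(F/\mathbb Q)$, then $E(F)$ is finite.

(C) (Ribet [15].) The torsion subgroup of $E(\mathbb Q^{\rm ab})$ is finite.

By (C), this torsion subgroup is defined over some field $\mathbb Q(\mu_M)$. If $q\nmid M$, then $K_q\cap\mathbb Q(\mu_M)=\mathbb Q$, so every torsion point of $E(K_q)$ lies in $E(\mathbb Q)$.

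### 6.1. The theorem

Since $L(E,1)\neq0$, the rational number $\rho$ is nonzero. Choose $c(E)$ greater than $2$, $N$, $M$ and the absolute value of the numerator of $\rho$. Choose it also so large that the last assertion of (A) holds for all $q>c(E)$.

Let $q$ satisfy conditions 1 and 2, and let $\chi$ be an even character modulo $q$. Its order divides $n$, so there are three cases.

1) If $\chi$ is trivial, then $L(E,\chi,1)\neq0$ by hypothesis.

2) If the order of $\chi$ is $n$, then $L(E,\chi,1)\ne0$ by (A).

3) Otherwise the order is a prime $\ell\mid n$. By condition 1, $\ell$ is odd and does not divide the numerator of $\rho$. By condition 2, it does not divide $\#E(\mathbb F_q)$. Lemma 2 gives $L(E,\chi,1)\neq0$.

By (B), the group $E(K_q^+)$ is finite. Since $q>M$, it is equal to $E(\mathbb Q)$. ∎

### 6.2. Corollaries 1 and 2

1) Let $D$ be squarefree with $L(E_D,1)\neq0$. Call $D$ *exceptional* if the number of primes $q\le x$ for which $E_D$ satisfies the conclusion of the theorem is $o(x/\log^2x)$.

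Let $D\neq D'$ be exceptional, and let $d$ be the squarefree part of $DD'$, so that $d\ne1$. Suppose that $d\neq3$, and take $(u,v)$ as in Lemma 3. For every large $q\in\mathcal Q(u,v)$,
$$a_q(E_{D'})=\Bigl(\frac dq\Bigr)a_q(E_D)=-a_q(E_D).$$
Such a prime satisfies condition 1 for both curves. By Lemma 4, it satisfies condition 2 for at least one of them. So the conclusion of the theorem holds at $q$ for $E_D$ or for $E_{D'}$. There are $\gg x/\log^2x$ such primes up to $x$, which contradicts the choice of $D$ and $D'$.

Hence $d=3$. One exceptional integer thus determines any other, and there are at most two. This proves Corollary 1.

2) Let $\mathcal Q'$ be the set of primes $q=2n+1$ in $\mathcal Q(3,80)$ such that $n$ is prime to $S(\epsilon_q)$ for both curves $E^+$ and $E^-$. By the proposition and Lemma 7, $\mathcal Q'$ has $\gg x/\log^2x$ elements up to $x$.

Let $q\in\mathcal Q'$ be large. Since $q\equiv3\pmod4$, we have $a_q(E^-)=-a_q(E^+)$. By (6), Lemma 4 and the theorem, one of the two curves, say $E$, satisfies $L(E,\chi,1)\neq0$ for every even $\chi$ modulo $q$.

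Every odd character modulo $q$ has the form $\chi=\epsilon_q\psi$, where the order of $\psi$ divides $n$.

- If $\psi$ is trivial, then $L(E,\chi,1)\neq0$ by Lemmas 1 and 5.
- If $\psi$ has order $n$, then $\chi$ has order $q-1$, and (A) applies.
- Otherwise $\psi$ has prime order $\ell\mid n$. Since $q\in\mathcal Q'$, the prime $\ell$ does not divide $S(\epsilon_q)$, and Lemma 2 gives $L(E,\chi,1)\neq0$.

So no twist of $L(E,s)$ by a character modulo $q$ vanishes at $1$. By (B) and (C), the group $E(K_q)$ is finite and equal to $E(\mathbb Q)$.

Every large $q\in\mathcal Q'$ is therefore suitable for $E^+$ or for $E^-$. For at least one of these curves, the number of suitable primes up to $x$ is not $o(x/\log^2x)$. This proves Corollary 2. ∎

## Bibliography

[1] C. Breuil, B. Conrad, F. Diamond and R. Taylor, On the modularity of elliptic curves over $\mathbb Q$: wild 3-adic exercises, *J. Amer. Math. Soc.* **14** (2001), 843–939.

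[2] L. Cai, J. Shu and Y. Tian, Explicit Gross–Zagier and Waldspurger formulae, *Algebra Number Theory* **8** (2014), 2523–2572.

[3] G. Chinta, Analytic ranks of elliptic curves over cyclotomic fields, *J. reine angew. Math.* **544** (2002), 13–24.

[4] J. E. Cremona, Algorithms for Modular Elliptic Curves, second edition, Cambridge University Press, 1997.

[5] A. Dasgupta and R. Khan, Upper bounds for analytic ranks of elliptic curves over cyclotomic fields, arXiv:2502.19566 (2025).

[6] J. Fearnley, H. Kisilevsky and M. Kuwata, Vanishing and non-vanishing Dirichlet twists of $L$-functions of elliptic curves, *J. London Math. Soc.* **86** (2012), 539–557.

[7] D. R. Heath-Brown, Artin's conjecture for primitive roots, *Quart. J. Math. Oxford* **37** (1986), 27–38.

[8] D. R. Heath-Brown, A mean value estimate for real character sums, *Acta Arith.* **72** (1995), 235–275.

[9] K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, *Astérisque* **295** (2004), 117–290.

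[10] A. Kraus, Sur le théorème de Fermat sur $\mathbb Q(\sqrt5)$, arXiv preprint (October 2014).

[11] Yu. I. Manin, Parabolic points and zeta functions of modular curves, *Math. USSR Izv.* **6** (1972), 19–64.

[12] B. Mazur and K. Rubin, Arithmetic conjectures suggested by the statistical behavior of modular symbols, *Exp. Math.* **32** (2023), 657–672.

[13] K. Ono and C. Skinner, Non-vanishing of quadratic twists of modular $L$-functions, *Invent. Math.* **134** (1998), 651–660.

[14] A. Perelli and J. Pomykała, Averages of twisted elliptic $L$-functions, *Acta Arith.* **80** (1997), 149–163.

[15] K. A. Ribet, Torsion points of abelian varieties in cyclotomic extensions, *Enseign. Math.* **27** (1981), 315–319.

[16] J.-L. Waldspurger, Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de symétrie, *Compositio Math.* **54** (1985), 173–242.

[17] S. Zhai, Non-vanishing theorems for quadratic twists of elliptic curves, *Asian J. Math.* **20** (2016), 475–502.

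[18] Power-saving bounds for analytic and Mordell–Weil ranks of elliptic curves over cyclotomic fields, arXiv:2612.16888 (2026).
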